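# A nontopologizable Jónsson division ring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct in ZFC a division ring of cardinality $\aleph_1$ whose only Hausdorff ring topology is discrete and whose proper subrings are all countable. This settles Markov's topologizability problem for associative rings and for division rings. It also gives an uncountable Jónsson ring and a noncommutative division ring without maximal subrings.

## 1. Introduction

A ring is *topologizable* if it has a nondiscrete Hausdorff topology in which subtraction and multiplication are continuous. We do not require continuity of inversion. Rings are associative unless stated otherwise.

**Previous results.** Markov asked whether every infinite group is topologizable. Counterexamples were given by Shelah under CH [14], and by Hesse and Ol'shanskii in ZFC (see [15]). Shelah's group is also *Jónsson*: its proper subgroups have smaller cardinality. Sipacheva [15] showed that it contains an unconditionally closed set that is not algebraic. Poór and Rinot [11] obtained a group with all these properties in ZFC.

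For rings, the best results I know are the following.

* Every countably infinite ring is topologizable (Arnautov [1]). So is every infinite commutative ring (Arnautov [2]; Hochster and Kiltinen [8] in the unital case).
* There is an infinite nontopologizable *nonassociative* ring (Arnautov [3]). See [12] for a survey of topologizability.
* Countable Jónsson rings were classified by Laffey [9]; see also the survey [7].
* A division ring has a maximal subring if it has a noncentral element algebraic over its centre (Azarang [4]).

To my knowledge, none of the following was known to exist, even consistently: an infinite nontopologizable associative ring, an uncountable associative Jónsson ring, or a noncommutative division ring without maximal subrings.

**Theorem (ZFC).** *Let $k$ be a finite or countable field and $\Delta$ a finite or countable division $k$-algebra. There is a division $k$-algebra $D\supseteq\Delta$ of cardinality $\aleph_1$ with the following properties.*

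*(a) The only Hausdorff ring topology on $D$ is discrete.*

*(b) The set $D\setminus\{0\}$ is closed in every Hausdorff ring topology, but it is not an intersection of finite unions of solution sets of polynomial equations over $D$.*

*(c) If $k$ is algebraically closed, every proper subring of $D$, with or without $1$, is countable. In particular, $D$ has no maximal subring.*

By [1], the cardinality in (a) is the least possible.

**Method.** We use the scheme of Shelah's construction as presented in [15]. We build an $\omega_1$-chain of countable structures, each a union of amalgams. In each amalgam we may impose one relation, expressing a prescribed element in terms of elements of the two factors. Following [11], we replace CH by a strong colouring and a subadditive function.

The new ingredient is a substitute for small cancellation theory in division rings. We impose a cubic relation and control the resulting amalgam by dimension inequalities (§4). Malnormality is replaced by a property of the bimodule of differentials (§8).

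**Quoted results.** Besides [1], which is needed only for (b), we use three published facts.

**(Q1)** Any two division $k$-algebras embed in a third. The tensor ring $T$ of a bimodule over a division ring is a free ideal ring. Hence $T$ embeds in a division ring $U$ that is a universal localization of $T$ (Cohn [6]). Moreover, $U\otimes_TU=U$ and $\operatorname{Tor}_1^T(U,U)=0$ ([5], [13, Ch. 4]).

**(Q2)** There is a function $e:[\omega_1]^2\to\omega$ such that, for all $\gamma<\beta<\alpha$, we have $e(\gamma,\alpha)\ne e(\beta,\alpha)$ and
$$e(\gamma,\alpha)\le\max\{e(\gamma,\beta),e(\beta,\alpha)\},\qquad e(\gamma,\beta)\le\max\{e(\gamma,\alpha),e(\beta,\alpha)\}.$$
This is Todorcevic's function $\bar\rho$ [16, §3.2].

**(Q3)** There is a colouring $[\omega_1]^2\to\omega$ such that, for all uncountable $A,B\subseteq\omega_1$, every colour occurs on some pair $\beta<\alpha$ with $\beta\in A$ and $\alpha\in B$ (Moore [10]).

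## 2. Ranks and differentials

The letters $H,K,L,M,N$ denote division $k$-algebras, and $k$ acts centrally on all bimodules. An *$L$-space* is a right vector space unless called left. We write $\dim$ for $\dim_k$. The letters $V$ and $\Lambda$ always denote finite-dimensional $k$-spaces.

For $H\subseteq L$ and a subset $S$ of an $L$-space $E$, let $r_H(S)$ be the dimension of the $H$-span of $S$. For left spaces we write $\ell_H(S)$. When $L\subseteq M$, we regard $E$ as a subset of $E\otimes_LM$. For a finite tuple $c$ in $L$, put $Vc=\sum_jVc_j$.

Every definition and statement has a *mirror image*, obtained by passing to opposite rings and transposing matrices. A property named without "right" or "left" is required on both sides.

We use three facts of linear algebra.

* **Monotonicity.** The number $r_H(S)-r_L(S)=\dim_L\ker(SH\otimes_HL\to E)$ does not decrease when $S$ grows.
* **Sylvester's inequality.** A tensor in $X\otimes_LY$ lies in $X_0\otimes_LY_0$ for unique smallest subspaces $X_0,Y_0$, its *supports*. Their common dimension is its *rank*, and
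$$\operatorname{rank}\sum_{i=1}^n x_i\otimes y_i\ \ge\ r_L(x_1,\dots,x_n)+\ell_L(y_1,\dots,y_n)-n.$$
* **Leading spaces.** For a subspace $Q\subseteq Y^t$, let $Q_i$ consist of the $i$th coordinates of those elements of $Q$ whose later coordinates vanish. The dimension of $Q$ is the sum of the dimensions of the $Q_i$.

### Differentials

Put
$$\Omega(L/H)=\ker(L\otimes_HL\to L),\qquad da=d_Ha=a\otimes1-1\otimes a.$$
The map $d$ is a derivation with kernel $H$, and its values generate $\Omega(L/H)$. For $v$ in an $L$-space $E$, we have $v\,da=va\otimes1-v\otimes a\in E\otimes_HL$.

Call $x_1,\dots,x_n\in L$ *free over $H$* if $dx_1,\dots,dx_n$ freely generate a sub-bimodule $(L\otimes_kL)^n$. By faithful flatness, this does not depend on the ambient division algebra $L$. If $H$ and the $x_i$ generate $L$ as a division algebra, then the $dx_i$ generate $\Omega(L/H)$.

**Lemma 2.1.** *Let $Y$ be an $N$-bimodule, $T$ its tensor ring, and $U$ as in (Q1). Then $y\mapsto d_Ny$ induces an isomorphism $U\otimes_NY\otimes_NU\to\Omega(U/N)$.*

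*Proof.* The standard exact sequence
$$0\to T\otimes_NY\otimes_NT\to T\otimes_NT\to T\to0$$
splits as a sequence of left $T$-modules. Apply $U\otimes_T-$ and then $-\otimes_TU$. Exactness is preserved because $\operatorname{Tor}_1^T(U,U)=0$. ∎

Taking $Y$ free, we can adjoin to $N$ any number of elements free over $N$.

### Expanding matrices

Let $B=(b_{ij})$ be a $p\times q$ matrix over $L$, and let $V\subseteq E^p$. Write $V\,dB$ for the set of elements $\sum_iv_i\,db_{ij}$ with $v\in V$ and $j\le q$. Write $r_L(V)$ for the rank of the set of all entries of elements of $V$. If $W$ is the $H$-span of the entries of $v$ and $vB$ for $v\in V$, then
$$V\,dB\subseteq\ker(W\otimes_HL\to E).\tag{2.1}$$

**Definition.** The matrix $B$ is *right $\lambda$-expanding for $(H,L)$* if, for every $L$-space $E$ and every $V\subseteq E^p$,
$$r_L(V\,dB)\ge\lambda\dim V+\tfrac12r_L(V).$$
A tuple is treated as a row for right expansion and as a column for left expansion.

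If the entries of $B$ are free over $H$, then $r_L(V\,dB)=q\dim V$, so $B$ is right $(q-p/2)$-expanding. In particular, a free $q$-tuple is $(q-1)$-expanding, and a $10\times10$ matrix with free entries is $5$-expanding.

For a tuple $c$ and $V\subseteq E$ we have
$$r_H(V+Vc)-r_H(V)\le r_L(V\,dc)\le r_H(V+Vc)-r_L(V).\tag{2.2}$$
The first inequality follows by reducing modulo $VH\otimes_HL$, and the second follows from (2.1). Hence
$$|r_L(V\,dc)-r_H(Vc)|\le\dim V.\tag{2.3}$$

## 3. Amalgams

Let $H\subseteq K$ and $H\subseteq L$. An *amalgam* is a division algebra $M$ generated by copies of $K$ and $L$ that agree on $H$. Inside $M\otimes_HM$ put
$$I(L)=M\otimes_L\Omega(L/H)\otimes_LM=\ker(M\otimes_HM\to M\otimes_LM),$$
and define $I(K)$ likewise. The *relation bimodule* of the amalgam is $Z=I(K)\cap I(L)$. Since $K$ and $L$ generate $M$,
$$\Omega(M/K)\cong I(L)/Z,\qquad\Omega(M/L)\cong I(K)/Z.\tag{3.1}$$

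For a finite-dimensional $H$-subspace $W$ of an $M$-space $E$, put
$$Z_W=(W\otimes_HM)\cap(E\otimes_MZ).$$
The natural map from $\ker(W\otimes_HM\to E\otimes_LM)$ to $\ker(WK\otimes_KM\to E)$ has kernel $Z_W$. Therefore
$$r_H(W)-r_L(W)\le r_K(W)-r_M(W)+\dim_MZ_W.\tag{3.2}$$

Call the amalgam *tame* if the inequalities
$$2\dim_MZ_W\le r_K(W)-r_M(W),\qquad 2\dim_MZ_W\le r_L(W)-r_M(W)$$
and their mirror images hold for all $W$.

**Lemma 3.1 (persistence).** *In a tame amalgam, a matrix that is right $\lambda$-expanding for $(H,L)$ is right $\lambda$-expanding for $(K,M)$. The same holds with $K$ and $L$ interchanged.*

*Proof.* Take $V\subseteq E^p$ and $W$ as in (2.1). The $M$-span of $V\,d_HB$ has dimension $r_L(V\,d_HB)$. It lies in $W\otimes_HM$ and vanishes in $E\otimes_LM$. So its map to $E\otimes_KM$ has kernel inside $Z_W$, and
$$r_M(V\,d_KB)\ge r_L(V\,d_HB)-\tfrac12\bigl(r_L(V)-r_M(V)\bigr)\ge\lambda\dim V+\tfrac12r_M(V).\qquad∎$$

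The next lemma is a form of Schofield's bimodule amalgamation [13, Ch. 13].

**Lemma 3.2.** *Let $Z_0\subseteq K\otimes_HL$ be a $(K,L)$-sub-bimodule not containing $1\otimes1$. There is an amalgam $M$ in which multiplication $K\otimes_HL\to M$ kills $Z_0$ and whose relation bimodule is $M\otimes_KZ_0\otimes_LM$.*

*Proof.* Let $X=(K\otimes_HL)/Z_0$, and let $x\ne0$ be the class of $1\otimes1$. Embed $K$ and $L$ in some $N$, with no condition on the two copies of $H$. Apply Lemma 2.1 to $Y=N\otimes_KX\otimes_LN$, obtaining $U$.

Embed $K$ in $U$ by inclusion, and embed $L$ by $\iota(a)=xax^{-1}$. These embeddings agree on $H$. Since $\sum b_i\iota(a_i)=(\sum b_ixa_i)x^{-1}$, multiplication kills $Z_0$. Let $M$ be generated by $K$ and $\iota L$. Then $Z_0\subseteq Z$.

Conversely, let $\sum u_i\otimes u_i'\in Z$. Its vanishing over $K$ gives $\sum u_i\otimes u_i'=0$ in $U\otimes_NU$. The map
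$$U\otimes_{\iota L}U\to U\otimes_NU,\qquad u\otimes u'\mapsto ux\otimes x^{-1}u'$$
is well defined, so also $\sum u_ix\otimes x^{-1}u_i'=0$. Subtracting gives $\sum u_i(d_Nx)x^{-1}u_i'=0$.

By Lemma 2.1, $\sum u_i\otimes x\otimes x^{-1}u_i'=0$ in $U\otimes_KX\otimes_LU$. Equivalently, $\sum u_i\otimes x\otimes u_i'=0$ when $L$ acts on the last factor through $\iota$. By flatness this already holds in $M\otimes_KX\otimes_LM$, which is $(M\otimes_HM)/(M\otimes_KZ_0\otimes_LM)$. ∎

For $Z_0=0$ we obtain an amalgam with $Z=0$, which we call *free*. It is tame.

## 4. The cubic amalgam

**Proposition 4.1.** *Let $a=(a_1,\dots,a_9)$ be $8$-expanding for $(H,L)$, and put $a_0=1$. Let $B=(b_{ij})_{0\le i,j\le9}$ be $5$-expanding for $(H,K)$. For every $h\in H$ there is a tame amalgam in which*
$$\sum_{i,j=0}^9a_ib_{ij}a_j=h.\tag{4.1}$$

*Proof.* **Step 1: construction.** Let $L'=L(s_1,\dots,s_9)$ with $s_1,\dots,s_9$ free over $L$. Put $s_0=h-\sum_{i\ge1}a_is_i$ and
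$$\rho_i=\sum_jb_{ij}\otimes a_j-1\otimes s_i\in K\otimes_HL'\qquad(0\le i\le9).$$
Consider the bimodule map $K^{10}\otimes_kL'\to K\otimes_HL'$ that sends the free generators to the $\rho_i$.

Write a nonzero element of its domain as $\sum_{l=1}^nv_l\otimes w_l$, where the $v_l\in K^{10}$ and the $w_l\in L'$ are $k$-bases of spaces $V$ and $\Lambda$. Its image is a sum of $20n$ terms:
$$\sum_{l,j}(v_lB)_j\otimes a_jw_l-\sum_{l,i}v_{li}\otimes s_iw_l.$$
By (2.1), the first factors have $H$-rank at least $r_K(V\,dB)\ge5n$.

For the second factors, put $S_1=\Lambda+a\Lambda$ and $S=S_1+\sum_{i\ge1}s_i\Lambda$. The mirror image of (2.2) gives $\ell_H(S_1)-\ell_L(S_1)\ge8n$ and $\ell_L(S)\ge9n$. By monotonicity, $\ell_H(S)\ge17n$.

By Sylvester's inequality, the image has rank at least $5n+17n-20n\ge2$. So the $\rho_i$ freely generate a sub-bimodule $Z_0$, and $1\otimes1\notin Z_0$.

Lemma 3.2 gives an amalgam $M$ of $K$ and $L'$ in which $s_i=\sum_jb_{ij}a_j$. Thus (4.1) holds, and $M$ is also an amalgam of $K$ and $L$.

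**Step 2: the relation bimodule.** The bimodule $I(K)\cap I(L')$ is free on $\rho_0,\dots,\rho_9$. It is therefore also free on $\zeta,\rho_1,\dots,\rho_9$, where $\zeta=\sum_{i\ge0}a_i\rho_i$.

In $M\otimes_LM$, the element $\rho_i$ maps to $d_Ls_i$, and $\zeta$ maps to $d_Lh=0$. Since $s_1,\dots,s_9$ are free over $L$, the bimodule $Z=I(K)\cap I(L)$ is free on $\zeta$.

Put $t_j=\sum_ia_ib_{ij}$. We have $\rho_i=\sum_j(db_{ij})a_j$, so differentiating (4.1) gives
$$\zeta=\sum_{i,j}a_i(db_{ij})a_j=-\sum_{i=1}^9\bigl((da_i)s_i+t_i\,da_i\bigr).\tag{4.2}$$

**Step 3: two of the four tameness inequalities.** Let $E$ be a right and $E'$ a left $M$-space. Let $v_1,\dots,v_n\in E$ and $w_1,\dots,w_n\in E'$ be $k$-independent families. We claim that
$$\tau=\sum_lv_l\zeta w_l\in E\otimes_HE'=(E\otimes_HL)\otimes_LE'$$
has rank at least $6n$ over $L$. By (4.2),
$$-\tau=\sum_l\sum_{i=1}^9(v_l\,da_i)\otimes s_iw_l+\sum_l\Bigl(\sum_{i=1}^9v_lt_i\,da_i\Bigr)\otimes w_l.$$
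In the first sum, the first factors have rank at least $8n$ by expansion. The second factors have rank at least $8n$, by freeness of the $s_i$ and the mirror image of (2.3). So the first sum has rank at least $8n+8n-9n=7n$. The second sum has rank at most $n$. This proves the claim.

It follows that every finite-dimensional $L$-subspace $Q\subseteq E\otimes_HL$ satisfies
$$\dim_M\bigl((Q\otimes_LM)\cap(E\otimes_MZ)\bigr)\le\tfrac16\dim_LQ.\tag{4.3}$$
Indeed, take a basis of the intersection, with $q$ elements, and regard it as a single tensor $\tau\in E\otimes_HM^q$. Write $\tau=\sum_{l\le n}v_l\zeta w_l$ with $w_l\in M^q$ and $n$ minimal. Then both families are $k$-independent, and $q\le n$. Since $\tau\in Q\otimes_LM^q$, the claim gives $6n\le\dim_LQ$.

Taking $Q=\ker(W\otimes_HL\to E)$ gives $6\dim_MZ_W\le r_H(W)-r_L(W)$. Together with (3.2), this yields
$$r_K(W)-r_M(W)\ge\tfrac56\bigl(r_H(W)-r_L(W)\bigr)\ge5\dim_MZ_W.\tag{4.4}$$

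Now let $W$ be a finite-dimensional left $H$-subspace of $E'$, and let $q=\dim_MZ_W$. Regard a basis of $Z_W$ as a tensor $\tau\in M^q\otimes_HW$. Write it as $\sum_{l\le n}v_l\zeta w_l$ with $n$ minimal, so again $q\le n$. The support $S\subseteq E'$ of $\tau$ over $L$ lies in $LW$ and in $\sum_lMw_l$. By the claim and monotonicity,
$$\ell_L(W)-\ell_M(W)\ge\ell_L(S)-\ell_M(S)\ge6n-n\ge5\dim_MZ_W.\tag{4.5}$$

**Step 4: $t_1,\dots,t_9$ are free over $L$.** Put $\sigma_j=\sum_ia_i\,db_{ij}\in I(K)$. Under (3.1), $\sigma_j$ maps to $d_Lt_j$. Also $\zeta=\sigma_0+\sum_{j\ge1}\sigma_ja_j$. So it suffices to show that $\sigma_0,\dots,\sigma_9$ freely generate a sub-bimodule.

Take a nonzero $\sum_{l\le n}v_l\otimes w_l\in M\otimes_kM^{10}$, where the $v_l$ and the $w_l$ are $k$-bases of $V$ and $\Lambda$. The corresponding combination of the $\sigma_j$ is a sum of $10n$ terms:
$$\sum_{l,i}v_la_i\otimes\Bigl(\sum_j(db_{ij})w_{lj}\Bigr)\in M\otimes_K\bigl(\Omega(K/H)\otimes_KM\bigr).$$
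The second factors have left $K$-rank at least $5n$, by left expansion of $B$.

For $W=(V+Va)H$, inequality (2.2) gives $r_H(W)-r_L(W)\ge8n$. By (4.4), the first factors have $K$-rank greater than $6n$. By Sylvester's inequality, the tensor is nonzero.

**Step 5.** Step 3 used only (4.2), the fact that $\zeta$ generates $Z$, the expansion of $a$, and the freeness of $s_1,\dots,s_9$ over $L$. By Step 4, the mirror argument applies with the $t_j$ in place of the $s_i$. This gives the mirror images of (4.4) and (4.5), so $M$ is tame. ∎

We call this $M$ the *cubic amalgam* for $(a,B,h)$.

## 5. Construction of $D$

Let $\Gamma=\{*\}\cup(\omega\times\omega)$. Regard the colouring in (Q3) as having values in $\Gamma\times\omega$, and let $\chi$ be its first coordinate. It has the following property.

**(C)** *If $A\subseteq\omega_1$ is uncountable, then for all but countably many $\alpha$, every element of $\Gamma$ equals $\chi(\beta,\alpha)$ for infinitely many $\beta\in A\cap\alpha$.*

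Indeed, by (Q3), each colour in $\Gamma\times\omega$ is missing from the pairs $(\beta,\alpha)$, $\beta\in A\cap\alpha$, for only countably many $\alpha$. Since $e(\cdot,\alpha)$ is injective, the ordinals $\beta$ in (C) can be chosen with $e(\beta,\alpha)$ arbitrarily large.

Put $F^\alpha_n=\{\beta<\alpha:e(\beta,\alpha)\le n\}$. These finite sets increase to $\alpha$, gaining at most one element at each step. By (Q2),
$$\beta\in F_n^\alpha\quad\Longrightarrow\quad F_n^\alpha\cap\beta=F_n^\beta.\tag{5.1}$$

We construct a continuous chain $(D_\alpha)_{\alpha<\omega_1}$ of countable division algebras with $D_0=\Delta$. Each $D_{\alpha+1}$ will be the union of a chain $(L^\alpha_n)_{n<\omega}$ with $L_n^\alpha\supseteq H_n^\alpha$. Here
$$H^\alpha_n=L_n^\gamma\ \text{ for }\gamma=\max F_n^\alpha,\qquad H_n^\alpha=\Delta\ \text{ if }F_n^\alpha=\varnothing.$$
When $L_n^\alpha$ is constructed, we enumerate as $(\theta^\alpha_{n,i})_{i<\omega}$ all triples consisting of a $9$-tuple, a $10\times10$ matrix and an element, all over $L_n^\alpha$.

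Suppose the construction is done below $\alpha$. By (5.1) and induction, $L_n^\beta\subseteq H_n^\alpha$ for every $\beta\in F_n^\alpha$. Hence the $H_n^\alpha$ increase with $n$ and have union $D_\alpha$.

Let $L_0^\alpha=H_0^\alpha(g_1^\alpha,g_2^\alpha,\dots)$, with the $g_i^\alpha$ free over $H_0^\alpha$. Given $L_n^\alpha$, there are two cases.

* If $F_{n+1}^\alpha=F_n^\alpha$, then $H_{n+1}^\alpha=H_n^\alpha$, by (5.1) and this same clause at smaller ordinals. Put $L_{n+1}^\alpha=L_n^\alpha$.
* Otherwise, there is a unique $\beta$ with $e(\beta,\alpha)=n+1$. We let $L_{n+1}^\alpha$ be an amalgam of $K=H_{n+1}^\alpha$ and $L=L_n^\alpha$ over $H=H_n^\alpha$, chosen as follows. Suppose $\chi(\beta,\alpha)=(j,i)$ with $j\le n$. Take $a$ and $h$ from $\theta^\alpha_{j,i}$, and take $B$ from $\theta^\beta_{j,i}$. If these satisfy the hypotheses of Proposition 4.1, use the cubic amalgam. In all other cases use the free amalgam.

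Let $D_{\alpha+1}$ be the direct limit of the $L_n^\alpha$. It contains $D_\alpha=\bigcup_nH_n^\alpha$. Finally, put $D=\bigcup_\alpha D_\alpha$.

We say "expanding at $(\alpha,n)$" for "expanding for $(H_n^\alpha,L_n^\alpha)$".

**Lemma 5.1.** *Suppose $B$ is right $\lambda$-expanding at $(\beta,j)$.*

*(i) It is right $\lambda$-expanding at $(\beta,n)$ for all $n\ge j$, and also for $(D_\beta,D_{\beta+1})$.*

*(ii) If $\beta<\alpha$ and $e(\beta,\alpha)=n+1\ge j$, it is right $\lambda$-expanding for $(H_n^\alpha,H_{n+1}^\alpha)$.*

*Proof.* (i) The first assertion is Lemma 3.1. For the second, note that $E\otimes_{D_\beta}D_{\beta+1}$ is the direct limit of the spaces $E\otimes_{H_n^\beta}L_n^\beta$. Any finitely many linear relations in the limit hold at a finite stage, so the inequality passes to the limit.

(ii) We use induction on $\alpha$. Let $\gamma=\max F_{n+1}^\alpha$.

If $\gamma=\beta$, then $H_{n+1}^\alpha=L_{n+1}^\beta$ and $F_{n+1}^\beta=F_n^\alpha$. By (5.1), each $\delta\in F_n^\alpha$ has $F_{n+1}^\delta=F_n^\delta$, so $L_{n+1}^\delta=L_n^\delta$. Hence $H_n^\alpha=H_{n+1}^\beta$, and (i) applies.

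If $\gamma>\beta$, then $\gamma=\max F_n^\alpha$, and $e(\beta,\gamma)=n+1$ by (5.1). By induction, $B$ is right $\lambda$-expanding for $(H_n^\gamma,H_{n+1}^\gamma)$. By Lemma 3.1, it is so for $(L_n^\gamma,L_{n+1}^\gamma)=(H_n^\alpha,H_{n+1}^\alpha)$. ∎

Applying (i) to $g_1^\alpha$ shows that $g_1^\alpha\notin D_\alpha$. Thus $|D|=\aleph_1$.

## 6. Large tuples generate $D$

A tuple $c$ in $D$ is *right $\lambda$-large over $H$* if $r_H(Vc)\ge\lambda\dim V$ for every $V$ in every $D$-space. This implies the same over any division subalgebra of $H$, including $k$. The tuple is *right $\lambda$-large at level $\alpha$* if it lies in $D_{\alpha+1}$ and is right $\lambda$-large over $D_\alpha$.

The following facts come from (2.3), Lemma 5.1(i) and the definitions. The first two hold on each side separately.

* **(L1)** A tuple in $L_n^\alpha$ that is $\lambda$-large at level $\alpha$ is $(\lambda-2)$-expanding at $(\alpha,n)$.
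* **(L2)** A tuple that is $\lambda$-expanding for $(H,L)$, where $L\subseteq D$, is $(\lambda-1)$-large over $H$. So a tuple that is $\lambda$-expanding at $(\alpha,n)$ is $(\lambda-1)$-large at level $\alpha$.
* **(L3)** If $u$ is right $\mu$-large over $k$, and $c$ is right $\lambda$-large over $H$ with $\lambda\ge0$, then $(u_ic_j)_{i,j}$ is right $\lambda\mu$-large over $H$. Multiplying a tuple on the left by a nonzero element preserves right largeness.

Call a pair $\beta<\alpha$ *free for tuples $(b,a)$* if $\chi(\beta,\alpha)=*$ and, for some $n$, we have $e(\beta,\alpha)=n+1$, $b\subseteq L_n^\beta$ and $a\subseteq L_n^\alpha$. Such pairs are plentiful:

**(F)** *Let tuples $b^\beta\subseteq D_{\beta+1}$ be given for uncountably many $\beta$. For all but countably many $\alpha$ and every tuple $a\subseteq D_{\alpha+1}$, there are infinitely many $\beta$ such that $\beta<\alpha$ is free for $(b^\beta,a)$.*

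To see this, pass to an uncountable set of $\beta$ on which $b^\beta\subseteq L_j^\beta$ for a fixed $j$, and apply (C).

For a free pair, write $H=H_n^\alpha$, $K=H_{n+1}^\alpha$, $L=L_n^\alpha$ and $M=L_{n+1}^\alpha$. This amalgam is free, so
$$\Omega(M/K)=M\otimes_L\Omega(L/H)\otimes_LM,\qquad d_K(xy)=x\,d_Hy\quad(x\in K,\ y\in L).\tag{6.1}$$
Moreover, (L1), Lemma 5.1(ii), Lemma 3.1 and (L2) give
$$b\text{ right }\lambda\text{-large at level }\beta\quad\Longrightarrow\quad b\text{ right }(\lambda-3)\text{-large over }L.\tag{6.2}$$

**Lemma 6.1.** *Let $a\in D_{\alpha+1}\setminus D_\alpha$, and let $\beta<\alpha$ be free for $(b,a)$. Suppose $b$ is right $\lambda$-large at level $\beta$ and right $\mu$-large over $k$. Suppose that $0\le\varepsilon\le1$ and*
$$r_L(V\,da)\ge\varepsilon\dim V+(1-\varepsilon)r_L(V)\tag{6.3}$$
*for all $V$ in $L$-spaces. Then $(b_ja)_j$ is right $((1-\varepsilon)\lambda+\varepsilon\mu-5)$-large at level $\alpha$.*

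Condition (6.3) always holds for $\varepsilon=0$, because $da\ne0$.

*Proof.* By (6.1), (6.3) and (6.2),
$$r_M\bigl(V\,d_K(b_ja)_j\bigr)=r_L\bigl((Vb)\,da\bigr)\ge\bigl(\varepsilon\mu+(1-\varepsilon)(\lambda-3)\bigr)\dim V.$$
So $(b_ja)_j$ is right $((1-\varepsilon)\lambda+\varepsilon\mu-4)$-expanding at $(\alpha,n+1)$. Now apply (L2). ∎

Let $m$ be a positive multiple of $1000$. Call an $m$-tuple *good at level $\alpha$* if it is $0.999m$-large at level $\alpha$ on both sides.

**Lemma 6.2.** *Let $b$ and $a$ be $m$-tuples, good at levels $\beta$ and $\alpha$ respectively, and let $\beta<\alpha$ be free for $(b,a)$. Index both tuples by pairs $(i,j)$ with $1\le i\le100$ and $1\le j\le p=m/100$. Then the $100$ elements $x_i=\sum_jb_{ij}a_{ij}$ are free over $K$.*

*Proof.* Take elements $\sum_{l\le n_i}v_{il}\otimes w_{il}\in M\otimes_kM$, one for each $i$, each written with $n_i$ minimal. Suppose $\nu=\sum n_i>0$. By (6.1), the corresponding combination of the $d_Kx_i$ is a sum of $p\nu$ terms:
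$$\sum_{i,j,l}v_{il}b_{ij}\otimes(da_{ij})w_{il}\in M\otimes_L\bigl(\Omega(L/H)\otimes_LM\bigr).$$

Let $V$ be the $k$-span of all the $v_{il}$. Consider the $L$-linear map $(V\otimes_kL)^m\to M$ that sends $v\otimes1$ in position $(i,j)$ to $vb_{ij}$. By (6.2), its kernel has dimension at most $(m/1000+3)\nu$. The first factors above are images of $p\nu$ independent vectors. So they have rank at least $(p-m/1000-3)\nu$.

In the same way, (L1) shows that the second factors have left rank at least $(p-m/1000-2)\nu$. By Sylvester's inequality, the tensor has rank at least $(m/125-5)\nu>0$. ∎

**Proposition 6.3.** *There is a noncommutative polynomial $f_m$, with integer coefficients and no constant term, that has the following property. If $U\subseteq D$ contains good $m$-tuples at uncountably many levels, then every $h\in D$ is a value of $f_m$ at elements of $U$.*

*Proof.* Define $f_m$ by substituting a sum of $m/100$ products of two variables for each of $a_1,\dots,a_9$ and each $b_{ij}$ in the left side of (4.1).

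By (F) and Lemma 6.2, for uncountably many $\alpha$ some $L_j^\alpha$ contains $100$ elements free over $H_j^\alpha$, each a sum of $m/100$ products of two elements of $U$. Arrange them as a $10\times10$ matrix $B^\alpha$, and let $a^\alpha$ consist of nine of them. By Lemma 5.1(i), $B^\alpha$ is $5$-expanding and $a^\alpha$ is $8$-expanding at $(\alpha,n)$ for all $n\ge j$.

After discarding countably many $\alpha$ and increasing $j$, we may assume $h\in H_j^\alpha$. Then there are an uncountable set $A$ and a fixed pair $(j,i)$ such that $(a^\alpha,B^\alpha,h)=\theta_{j,i}^\alpha$ for all $\alpha\in A$.

By (C), there are $\beta<\alpha$ in $A$ with $\chi(\beta,\alpha)=(j,i)$ and $e(\beta,\alpha)=n+1>j$. By Lemma 5.1, the triple $(a^\alpha,B^\beta,h)$ satisfies the hypotheses of Proposition 4.1 at this step. So $L_{n+1}^\alpha$ is its cubic amalgam, and (4.1) exhibits $h$ as a value of $f_m$. ∎

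## 7. Proof of (a) and (b)

**Proof of (a).** Suppose $D$ has a nondiscrete Hausdorff ring topology.

Every neighbourhood $U$ of $0$ is uncountable. Otherwise $U\subseteq D_\alpha$ for some $\alpha$, and for $g\notin D_\alpha$ the neighbourhood $U\cap gU$ would equal $\{0\}$.

Put $p=10^4$ and $m=p^2$. Since $f_m(0)=0$, there is a neighbourhood $U$ of $0$ on which $f_m$ never takes the value $1$. Choose a neighbourhood $U'$ of $0$ with $U'U'U'\subseteq U$.

By (L2), the tuple $g^\beta=(g_1^\beta,\dots,g_p^\beta)$ is $(p-2)$-large at level $\beta$. By continuity and nondiscreteness, there is $x_\beta\ne0$ with
$$g_i^\beta x_\beta g_j^\beta\in U'\qquad(1\le i,j\le p).$$
Choose an uncountable $A\subseteq\omega_1$ such that $x_\beta\in D_{\beta'}$ whenever $\beta<\beta'$ lie in $A$. For each $\alpha$, at most one $\beta\in A\cap\alpha$ has $x_\beta\notin D_\alpha$.

For uncountably many $\alpha$ there is an element $a\in U'\cap(D_{\alpha+1}\setminus D_\alpha)$. By (F), for all but countably many of these $\alpha$ we can choose $\beta\in A$ such that $\beta<\alpha$ is free for $(g^\beta,a)$ and $x_\beta\in D_\alpha$. Consider the $m$-tuple
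$$y_{ij}=a\,g_i^\beta x_\beta g_j^\beta\,a\in U\cap D_{\alpha+1}.$$

By Lemma 6.1 with $\varepsilon=0$, the tuple $(g_j^\beta a)_j$ is right $(p-7)$-large at level $\alpha$. The tuple $(ag_i^\beta x_\beta)_i$ is right $(p-2)$-large over $k$. By (L3), $y$ is right $(p-2)(p-7)$-large at level $\alpha$. The mirror argument gives the same on the left.

Since $(p-2)(p-7)>0.999m$, the set $U$ contains good $m$-tuples at uncountably many levels. By Proposition 6.3, $f_m$ takes the value $1$ on $U$, a contradiction. ∎

**Proof of (b).** This is the argument of [15, Lemma 1]. By (a), $D\setminus\{0\}$ is closed in every Hausdorff ring topology.

Suppose it is an intersection of finite unions of solution sets. One of these unions omits $0$, and so equals $D\setminus\{0\}$. Its finitely many coefficients lie in some countably infinite $D_\alpha$. Then $D_\alpha\setminus\{0\}$ is closed in every Hausdorff ring topology on $D_\alpha$, contrary to [1]. ∎

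## 8. Sparse bimodules

For (c) we need (6.3) with some $\varepsilon>0$ for every element $a$. We obtain it from the following property.

**Definition.** A $(K,L)$-bimodule $Y$ is *right sparse* if, for every finite-dimensional left $K$-subspace $P$, there is a constant $C(P)$ such that
$$\dim(P\cap Q)\le C(P)\dim_LQ$$
for all finite-dimensional right $L$-subspaces $Q$.

**Lemma 8.1.** *If $Y$ is right sparse, so are $K'\otimes_KY$ and $Y\otimes_LL'$ for all division algebras $K'\supseteq K$ and $L'\supseteq L$. In particular, free bimodules are sparse.*

*Proof.* In the first case, $P\subseteq K'\otimes_KP_0$ for some finite-dimensional $P_0\subseteq Y$. A right $K$-basis of $K'$ decomposes $K'\otimes_KY$ into copies of $Y$, and $Q$ lies in finitely many of them. The leading spaces of $P\cap Q$ lie in the spaces $P_0\cap Q_i$. So the constant $C(P_0)$ works.

In the second case, $P\subseteq\bigoplus_{i\le t}P_0\otimes w_i$, with $P_0$ finite-dimensional and the $w_i$ left $L$-independent. We may assume that $Q$ has a basis of $q$ elements of $P$. Their coordinates span an $L$-space $Q_0$ of dimension at most $tq$. Then
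$$P\cap Q\subseteq\bigoplus_{i\le t}(P_0\cap Q_0)\otimes w_i,$$
so the constant $t^2C(P_0)$ works.

Finally, a free bimodule is obtained by extending scalars from a $(k,k)$-bimodule, and every $(k,k)$-bimodule is sparse with constant $1$. ∎

**Proposition 8.2.** *Let $M$ be a free or cubic amalgam. If $\Omega(L/H)$ is sparse, then so is $\Omega(M/K)$.*

*Proof.* The free case follows from (3.1) and Lemma 8.1. In the cubic case we prove right sparseness, using $L'=L(s_1,\dots,s_9)$. The mirror proof uses $L(t_1,\dots,t_9)$ and Step 4 of §4.

Put $Y_0=M\otimes_L\Omega(L/H)$ and $Y=Y_0\otimes_LL'$. By Lemma 8.1, $Y$ is a right sparse $(M,L')$-bimodule. By (4.2),
$$\zeta=\omega_0+\sum_{i=1}^9\omega_is_i\quad\text{with }\omega_i\in Y_0.$$
Let $Z_1\subseteq Y$ be the sub-bimodule generated by $\zeta$. Then $\Omega(M/K)=(Y/Z_1)\otimes_{L'}M$, so it suffices to prove that $Y/Z_1$ is right sparse.

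Fix a finite-dimensional left $M$-subspace $P\subseteq Y$. Let $Q\supseteq Z_1$ be a right $L'$-subspace of $Y$ with $\dim_{L'}Q/Z_1=q<\infty$. We must bound the $k$-dimension of the image of $P\cap Q$ in $Y/Z_1$ by a constant times $q$.

Put $Q_0=Q\cap Y_0$. For each finite-dimensional $L$-subspace $Q'\subseteq Q_0$, inequality (4.3) shows that the image of $Q'\otimes_LL'$ in $Q/Z_1$ has dimension at least $\frac56\dim_LQ'$. Hence
$$\dim_LQ_0\le2q.\tag{8.1}$$

Define a left $M$-linear map
$$\nabla:Y\to Y\otimes_{L'}\Omega(L'/L)\subseteq Y\otimes_LL',\qquad\nabla(yw)=y\,d_Lw\quad(y\in Y_0,\ w\in L').$$
The free basis $d_Ls_1,\dots,d_Ls_9$ identifies its target with $Y^9\otimes_kL'$. With $\vec\omega=(\omega_1,\dots,\omega_9)$, we have
$$\nabla\zeta=\vec\omega\otimes1,\qquad\nabla(\pi w)=(\nabla\pi)w+\pi\,d_Lw\quad(\pi\in Y,\ w\in L').$$
Let $X$ be the $k$-space $Y^9/(Q^9+M\vec\omega)$. These formulas show that $\nabla$ induces a right $L'$-linear map $\Phi:Q\to X\otimes_kL'$ that kills $Z_1$.

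By left linearity, $\nabla P\subseteq Y^9\otimes\Lambda$ for some finite-dimensional $k$-space $\Lambda\subseteq L'$ depending only on $P$. We bound the image and the kernel of $\Phi$ on $P\cap Q$.

*The image.* The $L'$-span of $\Phi(P\cap Q)$ is spanned by at most $q$ elements of $X\otimes\Lambda$. Their supports in $X$ span a space $X_0$ of dimension at most $q\dim\Lambda$. So $\Phi(P\cap Q)\subseteq X_0\otimes\Lambda$, and this has dimension at most $q(\dim\Lambda)^2$.

*The kernel.* Let $\pi\in P\cap Q$ with $\Phi\pi=0$. Then
$$\nabla\pi\equiv\sum_lv_l\vec\omega\otimes w_l\pmod{Q^9\otimes L'}$$
for some $v_l\in M$ and $w_l\in\Lambda$. Put $\pi'=\pi-\sum_lv_l\zeta w_l$. This element is congruent to $\pi$ modulo $Z_1$. It lies in $Q$ and in the fixed finite-dimensional left space $P'=P+M\zeta\Lambda$. Moreover,
$$\nabla\pi'\in Q^9\otimes_kL'=Q\otimes_{L'}\Omega(L'/L)\subseteq Q\otimes_LL'.$$
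Write $\pi'=\sum y_iu_i$, with $y_i\in Y_0$ and the $u_i\in L'$ left $L$-independent. Then
$$\sum y_i\otimes u_i=\pi'\otimes1-\nabla\pi'\in Q\otimes_LL',$$
so every $y_i$ lies in $Q_0$. Thus $\pi'\in P'\cap(Q_0\otimes_LL')$. By (8.1), this space has $k$-dimension at most $2qC(P')$.

Altogether, the image of $P\cap Q$ in $Y/Z_1$ has dimension at most $\bigl((\dim\Lambda)^2+2C(P')\bigr)q$. ∎

The bimodule $\Omega(L_0^\alpha/H_0^\alpha)$ is free. By induction on $n$, every $\Omega(L_n^\alpha/H_n^\alpha)$ is therefore sparse.

## 9. Proof of (c)

In this section $k$ is algebraically closed.

**Lemma 9.1.** *For each $a\in D_{\alpha+1}\setminus D_\alpha$ there is $\varepsilon\in(0,1]$ such that (6.3) and its mirror image hold for $(D_\alpha,D_{\alpha+1})$ and for every pair $(H_n^\alpha,L_n^\alpha)$ with $a\in L_n^\alpha$.*

*Proof.* We first note a reduction. Suppose that
$$r_L(V\,da)\ge\lambda\dim V+\gamma\quad\text{for all nonzero }V\subseteq L.$$
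Then $r_L(V\,da)\ge\lambda\dim V+\gamma\,r_L(V)$ for $V$ in any $L$-space. To see this, choose an $L$-basis of $VL$ inside $V$. The $r_L(V)$ leading spaces $V_i\subseteq L$ of $V$ are nonzero, and the leading spaces of the $L$-span of $V\,da$ contain the $V_i\,da$. Now sum over $i$.

Take the first $n$ with $a\in L=L_n^\alpha$. Sparseness, applied to $P=L\,da$, gives $C\ge1$ with $r_L(V\,da)\ge(\dim V)/C$ for all $V\subseteq L$. Also $r_L(V\,da)\ge1$ if $V\ne0$. Average these two bounds and apply the reduction. This shows that $a$ is right $\delta$-expanding at $(\alpha,n)$, where $\delta=1/(2C)$. By Lemma 5.1(i), the same holds for every pair $(H,L)$ in the statement.

For such a pair, we claim that $r_L(V\,da)\ge2$ whenever $V\subseteq L$ and $\dim V\ge2$. Suppose not. After multiplying $V$ on the left, we may assume that it contains $1$ and some $v\notin k$. Then $v\,da\in(da)L$, and hence $k[v]\,da\subseteq(da)L$. By $\delta$-expansion, $k[v]$ is finite-dimensional. This is impossible, since $k$ is algebraically closed.

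Averaging again gives $r_L(V\,da)\ge1+\frac\delta2\dim V$ when $\dim V\ge2$. When $\dim V=1$, the rank is $1$. So, with $\varepsilon=\delta/2$, every nonzero $V\subseteq L$ satisfies $r_L(V\,da)\ge\varepsilon\dim V+1-\varepsilon$. The reduction gives (6.3).

The mirror argument is the same. Since (6.3) remains true when $\varepsilon$ is decreased, one $\varepsilon$ serves both sides. ∎

**Lemma 9.2.** *Let $\alpha_1<\dots<\alpha_m$, and let $a_j\in D_{\alpha_j+1}\setminus D_{\alpha_j}$ satisfy Lemma 9.1 with the same $\varepsilon$. Then $(a_1,\dots,a_m)$ is $(m-1/\varepsilon)$-large over $k$.*

*Proof.* Put $K_j=D_{\alpha_j}$ and $L_j=D_{\alpha_j+1}$. For $V$ in a $D$-space $E$, consider the map $V^m\to E$ given by $(v_j)\mapsto\sum v_ja_j$. Let $V_j$ be the leading spaces of its kernel.

Since $a_i\in K_j$ for $i<j$, we have $V_ja_j\subseteq VK_j$. Hence $V_j\,d_{K_j}a_j$ lies in $\ker(VK_j\otimes_{K_j}L_j\to E)$. By (6.3),
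$$\varepsilon\dim V_j\le r_{K_j}(V)-r_{L_j}(V).$$
Since $L_j\subseteq K_{j+1}$, the right sides sum to at most $\dim V$. So the kernel has dimension at most $(\dim V)/\varepsilon$. The left side is symmetric. ∎

**Proof of (c).** Let $R$ be an uncountable subring of $D$. There is $\varepsilon>0$ such that, for uncountably many $\alpha$, the ring $R$ contains an element of $D_{\alpha+1}\setminus D_\alpha$ satisfying Lemma 9.1 with this $\varepsilon$. Choose a multiple $m$ of $1000$ with $m\ge7000/\varepsilon$, and put $\mu=m-1/\varepsilon$.

Call a real number $\lambda$ *attained* if, for uncountably many $\alpha$, the ring $R$ contains an $m$-tuple that is $\lambda$-large at level $\alpha$ and $\mu$-large over $k$. By Lemma 9.2, $0$ is attained.

Suppose $\lambda$ is attained by tuples $b^\beta$. By (F), for uncountably many $\alpha$ there are an element $a\in R$ as above and a pair $\beta<\alpha$ that is free for $(b^\beta,a)$. The tuple $(ab_j^\beta a)_j$ lies in $R$ and is $\mu$-large over $k$. By Lemma 6.1, (L3) and their mirror images, it is $\lambda'$-large at level $\alpha$, where
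$$\lambda'=(1-\varepsilon)\lambda+\varepsilon\mu-5.$$
So $\lambda'$ is attained.

The iterates of $\lambda\mapsto\lambda'$, starting from $0$, converge to
$$\mu-5/\varepsilon=m-6/\varepsilon>0.999m.$$
After finitely many iterations, we conclude that $R$ contains good $m$-tuples at uncountably many levels. By Proposition 6.3, $R=D$.

Finally, adjoining one element to a countable subring gives a countable, hence proper, subring. So $D$ has no maximal subring. ∎
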